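\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ptp}{\mathbin{\widehat\otimes}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The Global Dimension of $C{[0,1]}$ is Infinite]{The Global Dimension of the Banach Algebra $C[0,1]$ is Infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46M18, 46H25; Secondary 16E10, 46L05, 06E15}
\keywords{Projective dimension, global dimension, Banach modules, $C^*$-algebras, commuting idempotents, Ramsey's theorem}

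\begin{abstract}
We show that a Banach algebra has a module of infinite projective dimension whenever it contains an amenable subalgebra which moves a vector in a Hilbert space representation in sufficiently many orthogonal directions. It follows that $C[0,1]$, and every $C^*$-algebra with an infinite dimensional irreducible representation, has infinite global dimension. For compact metrizable $K$, the global dimension of $C(K)$ is $0$, $2$ or $\infty$, and the derived sets of $K$ determine which. This answers long standing questions of A.~Ya.~Helemskii.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\mathcal B$ be a Boolean algebra with Stone space $K$. The complex linear combinations of the idempotents in $\mathcal B$ form a commutative von Neumann regular ring, whose completion is the Banach algebra $C(K)$. When $\mathcal B$ is countable, the regular ring has global dimension at most one. The corresponding number for the completion is the subject of an old problem in the homology of Banach algebras (see \cite{Hbook,H31}), which may be put as follows.

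\begin{quotation}
What is the global dimension of $C(K)$ when $K$ is the Cantor set or the interval $[0,1]$? What is it for the algebras of compact and of bounded operators on an infinite dimensional Hilbert space?
\end{quotation}

We prove that it is infinite in all of these cases. More generally, it is infinite for every $C^*$-algebra which has an infinite dimensional irreducible representation, or a commutative $C^*$-subalgebra whose spectrum has nonempty derived sets of all finite orders. This lets us compute it for every compact metrizable $K$.

For regular rings, large dimensions come from large cardinals of generators. Pierce \cite{Pierce} showed that the free Boolean ring on $\aleph_n$ generators has global dimension $n+1$. Osofsky made the subscript of $\aleph_n$ into a general tool \cite{Osub}, and in \cite{Olat} took up Wiegand's question of how such dimensions depend on the coefficients. That paper is our point of departure, but none of its results is used here.

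On the Banach side, Helemskii \cite{H72} proved that a commutative Banach algebra with infinite spectrum has global dimension at least $2$. The same lower bound was obtained by Lykova \cite{Lykova} for infinite dimensional CCR algebras, and by Aristov \cite{Aristov} for further classes of separable $C^*$-algebras. Moran \cite{Moran} found nonmetrizable $K$ for which $C(K)$ has infinite global dimension, and Sheinberg \cite{Sheinberg} proved the dimension infinite for group algebras of noncompact amenable groups. For metrizable $K$ with an empty derived set of finite order the dimension is at most $2$; see \cite{Tabaldyev} for work on these algebras. We know of no earlier lower bound greater than $2$ for $C(K)$ with $K$ metrizable, or for the compact operators.

The difficulty is that the usual tests detect nothing. These algebras are separable, so there are no uncountable chains to count, and they are amenable, so cohomology with dual coefficients vanishes. We use a long finite chain of approximate diagonals instead. A short resolution would give a bounded chain map, and Ramsey's theorem makes this map behave uniformly along a subchain. Orthogonality in Hilbert space then shows that a certain alternating sum stays close to $1$ in every degree. This use of Ramsey's theorem is modelled on the spreading models of Brunel and Sucheston \cite{BS}, and Lemma~\ref{exchange} is a quantitative form of the stability of Hilbert space in the sense of Krivine and Maurey \cite{KM}.

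Section~\ref{general} proves a general theorem on Banach algebras. Section~\ref{cstar} applies it to $C^*$-algebras and answers the questions above.

\section{A theorem on Banach algebras}\label{general}

In this section $R$ is a complex Banach algebra with an identity of norm one, $D$ is a closed subalgebra containing the identity, and modules are unital left Banach $R$-modules.

Call $v\in D$ a \emph{unitary} if it is invertible in $D$ and $\|v\|=\|v^{-1}\|=1$. A \emph{pointed representation} of $R$ is a unital contractive representation on a Hilbert space $H$, together with a unit vector $\Omega\in H$. Unitaries act on $H$ as unitary operators.

Consider the following game with $r$ rounds. In round $n$, the first player names a positive integer $N_n$, and the second answers with a set $V_n$ of $N_n$ unitaries of $D$. The second player wins if there is a pointed representation of $R$ in which, for each $n\le r$, the vectors $v\Omega$ $(v\in V_n)$ are orthonormal. This representation may be chosen after the last round. We say that $D$ is \emph{diffuse in $R$} if the second player has a winning strategy for every $r$.

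\begin{theorem}\label{main}
If $D$ is amenable and diffuse in $R$, then the module $c_0(R)$ of null sequences in $R$ has infinite projective dimension.
\end{theorem}

For example, the hypotheses hold for $R=\ell^1(G)$ and $D=\ell^1(G_0)$, where $G_0$ is an infinite amenable subgroup of $G$: play group elements and use the regular representation.

\subsection{Basic notation.}

We use the relative homological algebra of \cite{Hbook}. A module is projective if it is a retract of $R\ptp E$ for a Banach space $E$, where $\ptp$ is the projective tensor product. Resolutions are required to be \emph{admissible}, that is, to split as complexes of Banach spaces. The least length of a projective resolution of $X$ is $\pd X$.

The bar resolution of $X$ has terms
\[
B_j(X)=R^{\ptp(j+1)}\ptp X\quad(j\ge0),\qquad B_{-1}(X)=X,
\]
and differential $d=\sum_{t=0}^j(-1)^td_t$. Here the factors are numbered from $0$, and $d_t$ multiplies the factors in places $t$ and $t+1$. A module map induces a chain map, of no larger norm, by acting on the last factor.

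Put $W_j=B_j(R)$. This is a bimodule through its first and last factors. For $x\in X$ and $G\in W_j$, let $G\cdot x\in B_j(X)$ be the image of $G$ under the chain map induced by $a\mapsto ax$.

We need amenability only through approximate diagonals \cite{Jdiag}. There is a constant $M\ge1$ such that, for every finite $V\subseteq D$ and every $\eta>0$, there is a finite convex combination
\begin{equation}\label{diag}
\Delta=\sum_\alpha\lambda_\alpha\,a_\alpha\otimes b_\alpha\in W_0,\qquad \|a_\alpha\|\le1,\quad\|b_\alpha\|\le M,
\end{equation}
with $d\Delta=1$ and $\|v\Delta-\Delta v\|\le\eta$ for all $v\in V$. To get $d\Delta=1$ exactly, replace a term of an approximate diagonal by a nearby algebraic tensor $\Delta'$ and add $(1-d\Delta')\otimes1$.

\subsection{Reduction to a finite family of tensors.}\label{reduction}

Let $X=c_0(R)$. Write $\pi_n:X\to R$ for the $n$th coordinate map, and also for the chain map it induces. Write $e_n$ for the sequence with $1$ in place $n$ and $0$ elsewhere.

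For the rest of the section, assume that $D$ is amenable and diffuse in $R$ and that $\pd X<k$ for some integer $k\ge1$. We shall reach a contradiction. Mapping the bar resolution to a resolution of length less than $k$ and back, we obtain a chain map of bounded module maps
\[
\phi_j:B_j(X)\longrightarrow B_j(X),\qquad \phi_{-1}=\mathrm{id},\quad\phi_k=0 .
\]
Set
\[
C=M^{k+2}\max_{-1\le j\le k}\|\phi_j\|,\qquad \eps=\frac1{8\,(k+2)!},
\]
and fix an integer $N$ with $2C/\sqrt N\le\eps$.

We next choose the number $r$ of rounds. A \emph{configuration} is a triple $(I,n,\mm)$, where $I\subseteq\{1,\dots,r\}$ has between $1$ and $k+1$ elements, $\max I<n\le r$, and $\mm$ is a tuple of length $|I|$ with entries in $\{1,\dots,r\}\cup\{\infty\}$. A configuration mentions at most $2k+3$ integers. Two configurations are \emph{similar} if an order preserving bijection between the integers they mention carries one to the other.

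The number of similarity classes is bounded in terms of $k$, and a configuration is determined by its class and the set of integers it mentions. Cut the disc $|z|\le C$ into finitely many pieces of diameter at most $\eps$, and apply the finite Ramsey theorem once for each class. This gives an $r$ with the following property.

\begin{quotation}
$(*)$ For every function from configurations to the disc $|z|\le C$, there is a set $L\subseteq\{1,\dots,r\}$ of size $(k+1)(2N+1)$ such that any two similar configurations whose integers lie in $L$ have values within $\eps$ of each other.
\end{quotation}

Fix this $r$ and a winning strategy for the second player. We construct tensors $\Delta_n\in W_0$ and finite dimensional subspaces $\mathbb C1=R_1\subseteq R_2\subseteq\dots\subseteq R_{r+1}$ of $R$. Given $R_n$, with $n\le r$, carry out three steps.

\smallskip
{\sc Step 1:} Name an integer $N_n\ge C\dim R_n/\eps$, and let $V_n$ be the answer given by the strategy.

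\smallskip
{\sc Step 2:} Choose $\Delta_n$ as in \eqref{diag}, with
\[
\|v\Delta_n-\Delta_nv\|\le\frac{\eps}{(k+2)C}\qquad(v\in V_1\cup\dots\cup V_n).
\]
For $I=\{i_0<\dots<i_j\}\subseteq\{1,\dots,n-1\}$ with $j\le k$, put
\[
\sigma_I=\Delta_{i_0}*\dots*\Delta_{i_j}\in W_j,\qquad\sigma_\emptyset=1\in W_{-1},
\]
where $*$ concatenates tensors and multiplies the two factors which become adjacent. Writing $\Delta_n=\sum\lambda_\alpha a_\alpha\otimes b_\alpha$, define
\begin{equation}\label{defF}
F_{I,n}=\sum_\alpha\lambda_\alpha\,\bigl(\pi_n\phi_j(\sigma_I\cdot a_\alpha e_n)\bigr)\,b_\alpha\in W_j .
\end{equation}

\smallskip
{\sc Step 3:} For each such nonempty $I$, choose a finite sum $F'_{I,n}$ of elementary tensors with $\|F_{I,n}-F'_{I,n}\|\le\eps$. Let $R_{n+1}=R_n+\sum_ffR_n$, where $f$ runs over all the factors of all these elementary tensors.

\begin{lemma}\label{tensors}
The tensors $F_{I,n}$ have the following properties.
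\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\|F_{I,n}\|\le C$, $F_{\emptyset,n}=1$, and $F_{I,n}=0$ if $|I|=k+1$.
\item If $I=\{i_0<\dots<i_j\}$, then $dF_{I,n}=\sum_{s=0}^j(-1)^sF_{I\setminus\{i_s\},n}$.
\item If $l<\min I$ and $v\in V_l$, then $\|vF_{I,n}-F_{I,n}v\|\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a bilinear map $\Psi:W_j\times W_0\to W_j$ by
\[
\Psi(G,a\otimes b)=\bigl(\pi_n\phi_j(G\cdot ae_n)\bigr)b .
\]
Its norm is at most $\|\phi_j\|$, and $F_{I,n}=\Psi(\sigma_I,\Delta_n)$. Part (a) follows from $\|\sigma_I\|\le M^{j+1}$, $\phi_{-1}=\mathrm{id}$, $d\Delta_n=1$ and $\phi_k=0$.

Since $d\Delta_{i_s}=1$, we have $d_s\sigma_I=\sigma_{I\setminus\{i_s\}}$. Also $\Psi(\,\cdot\,,\Delta_n)$ is a chain map. This proves (b).

For (c), use the identities
\begin{gather*}
v\Psi(G,\Delta)=\Psi(vG,\Delta),\qquad \Psi(Gv,\Delta)=\Psi(G,v\Delta),\\
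\Psi(G,\Delta v)=\Psi(G,\Delta)v,\qquad (Gv)*\Delta=G*(v\Delta).
\end{gather*}
They let us move $v$ from left to right past $\Delta_{i_0},\dots,\Delta_{i_j},\Delta_n$ in turn. There are $j+2$ moves, and each causes an error of at most $\|\phi_j\|M^{j+1}\eps/((k+2)C)\le\eps/(k+2)$.
\end{proof}

\subsection{Three estimates in Hilbert space.}

Let $(H,\Omega)$ be a pointed representation which witnesses the second player's win. For $n\le r+1$, let $E_n$ be the orthogonal projection onto $R_n\Omega$, and put $E_\infty=1$. These projections increase with $n$. For a tuple $\mm=(m_0,\dots,m_j)$ with entries in $\{1,\dots,r+1,\infty\}$, define a functional on $W_j$ by
\[
\tau_\mm(f_0\otimes\dots\otimes f_{j+1})=\langle f_0E_{m_0}f_1E_{m_1}\cdots f_jE_{m_j}f_{j+1}\Omega,\ \Omega\rangle .
\]
It has norm at most one. For the empty tuple the formula is $\tau(f)=\langle f\Omega,\Omega\rangle$.

The first estimate says that a small entry makes the value small.

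\begin{lemma}\label{low}
If some entry of $\mm$ is less than $\min I$, then $|\tau_\mm(F_{I,n})|\le2\eps$.
\end{lemma}

\begin{proof}
Let $l$ be that entry, and consider the functional
\[
\tau'(G)=\frac1{N_l}\sum_{v\in V_l}\tau_\mm(v^{-1}Gv).
\]
Suppose $G=f_0\otimes\dots\otimes f_{j+1}$ has factors of norm at most one. Then $\tau_\mm(v^{-1}Gv)=\langle Tv\Omega,v\Omega\rangle$, where $T=f_0E_{m_0}\cdots E_{m_j}f_{j+1}$. This operator is a contraction of rank at most $\dim R_l$, so its trace norm is at most $\dim R_l$. The vectors $v\Omega$ are orthonormal. Hence
\[
\|\tau'\|\le\dim R_l/N_l\le\eps/C,
\]
and $|\tau'(F_{I,n})|\le\eps$. By Lemma~\ref{tensors}(c), $\tau'(F_{I,n})$ is within $\eps$ of $\tau_\mm(F_{I,n})$.
\end{proof}

The other two estimates rest on the inequality
\begin{equation}\label{bessel}
\sum_{s=1}^N\|P_s\zeta\|\le\sqrt N\,\|\zeta\|,
\end{equation}
valid for mutually orthogonal projections $P_1,\dots,P_N$.

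\begin{lemma}\label{exchange}
Single out two positions of $\mm$ and fix the other entries. Write $\tau_{p,q}$ for $\tau_\mm$ with $p$ in the first of these positions and $q$ in the second. If $p_1<q_1<\dots<p_N<q_N\le r$, then for every $G\in W_j$,
\[
\sum_{s=1}^N|\tau_{p_s,q_s}(G)-\tau_{q_s,p_s}(G)|\le2\sqrt N\,\|G\| .
\]
\end{lemma}

\begin{proof}
The left side is a continuous seminorm in $G$. So it is enough to bound it by $2\sqrt N$ on an elementary tensor whose factors have norm at most one. For such a tensor, $\tau_{p,q}(G)=\langle TE_q\xi,E_p\zeta\rangle$, where $T$, $\xi$ and $\zeta$ have norm at most one and do not depend on $p$ or $q$. With $P_s=E_{q_s}-E_{p_s}$, we get
\[
\tau_{p_s,q_s}(G)-\tau_{q_s,p_s}(G)=\langle TP_s\xi,E_{p_s}\zeta\rangle-\langle TE_{p_s}\xi,P_s\zeta\rangle .
\]
Now apply \eqref{bessel} to $\xi$ and to $\zeta$.
\end{proof}

The next lemma is the only place where we use the supremum norm on $X$.

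\begin{lemma}\label{infinity}
Fix $I$ with $|I|=j+1$, where $0\le j\le k$. Single out one position of $\mm$, and fix finite entries in the others. Write $\tau_p$ for $\tau_\mm$ with $p$ in the distinguished position. Suppose that $p_1<n_1<\dots<p_N<n_N\le r$, and that $p_1$ exceeds the elements of $I$ and the fixed entries. Then
\[
\sum_{s=1}^N|\tau_{p_s}(F_{I,n_s})-\tau_\infty(F_{I,n_s})|\le C\sqrt N+2N\eps .
\]
\end{lemma}

\begin{proof}
Let $t$ be the distinguished position and put $q_s=n_s+1$. Evaluate $\tau_{q_s}$ on one of the elementary tensors in $F'_{I,n_s}$. The vector to which $E_{q_s}$ is applied lies in $f_{t+1}R_{n_s}\Omega$. Indeed, either $t=j$ and $1\in R_{n_s}$, or the next projection to the right has index less than $n_s$. By Step 3, $E_{q_s}$ fixes this vector. So $\tau_{q_s}$ and $\tau_\infty$ agree on $F'_{I,n_s}$, and they differ by at most $2\eps$ on $F_{I,n_s}$.

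Put $\theta_s=\tau_{q_s}-\tau_{p_s}$. It remains to show that
\begin{equation}\label{jump}
\sum_{s=1}^N|\theta_s(F_{I,n_s})|\le C\sqrt N .
\end{equation}
Choose scalars $c_s$ of modulus one with $c_s\theta_s(F_{I,n_s})\ge0$. Let $(a_s,b_s)$ be a random pair, distributed according to the convex combination \eqref{diag} which defines $\Delta_{n_s}$. Let $\omega_1,\dots,\omega_N$ be uniform random signs, independent of each other and of the pairs. Define a random element of $X$ and a random functional on $B_j(X)$ by
\[
x=\sum_s\omega_sa_se_{n_s},\qquad
\Theta(G)=\sum_sc_s\omega_s\,\theta_s\bigl((\pi_{n_s}G)b_s\bigr).
\]
Then $\|x\|\le1$.

To bound $\Theta$, let $G=f_0\otimes\dots\otimes f_j\otimes y$ have factors of norm at most one. The $s$th term of $\Theta(G)$ has the form $\langle P_s\xi_s,\zeta\rangle$, where $\|\xi_s\|\le M$ and
\[
P_s=E_{q_s}-E_{p_s},\qquad \zeta=(f_0E_{m_0}\cdots E_{m_{t-1}}f_t)^*\,\Omega .
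\]
The vector $\zeta$ has norm at most one and does not depend on $s$. The $P_s$ are mutually orthogonal, since $q_s\le p_{s+1}$. So \eqref{bessel} gives $\|\Theta\|\le M\sqrt N$, and therefore
\[
|\Theta(\phi_j(\sigma_I\cdot x))|\le M\sqrt N\,\|\phi_j\|\,M^{j+1}\le C\sqrt N .
\]
Averaging $\Theta(\phi_j(\sigma_I\cdot x))$ over the signs removes the cross terms and leaves
\[
\sum_sc_s\,\theta_s\Bigl(\bigl(\pi_{n_s}\phi_j(\sigma_I\cdot a_se_{n_s})\bigr)b_s\Bigr).
\]
By \eqref{defF}, the average of this over the pairs is the left side of \eqref{jump}.
\end{proof}

\subsection{The proof of Theorem~\ref{main}.}

\begin{proof}
Apply $(*)$ to the function $(I,n,\mm)\mapsto\tau_\mm(F_{I,n})$. Divide the resulting set $L$ into $k+1$ consecutive blocks of $2N+1$ elements, numbered $0,\dots,k$. Let $i_s$ and $m_s$ be the first and second elements of block $s$, and let $n=\max L$. Thus
\[
i_0<m_0<i_1<m_1<\dots<i_k<m_k<n .
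\]
Write $I_j=\{i_0,\dots,i_j\}$. We record three consequences of the lemmas, for $0\le j\le k$.

\smallskip
(i) \emph{Let $\mm$ be an arrangement of $m_0,\dots,m_j$, and let $\mm'$ be obtained from it by replacing $m_j$ by $\infty$. Then $|\tau_\mm(F_{I_j,n})-\tau_{\mm'}(F_{I_j,n})|\le5\eps$.}

Use the $2N$ elements of $L$ above $i_k$ as $p_1<n_1<\dots<p_N<n_N$ in Lemma~\ref{infinity}. Some term of the sum there is at most $C/\sqrt N+2\eps\le3\eps$. The two configurations in that term are similar to $(I_j,n,\mm)$ and $(I_j,n,\mm')$, and each comparison costs at most $\eps$.

\smallskip
(ii) \emph{Let $0<s<j$ and $I=I_j\setminus\{i_s\}$. Let $\mm$ be an arrangement of $m_0,\dots,m_{j-1}$, and let $\mm'$ be obtained from it by exchanging $m_{s-1}$ and $m_s$. Then $|\tau_\mm(F_{I,n})-\tau_{\mm'}(F_{I,n})|\le3\eps$.}

Use the $2N$ elements of $L$ between $i_{s-1}$ and $i_s$ as $p_1<q_1<\dots<p_N<q_N$ in Lemma~\ref{exchange}, with $G=F_{I,n}$. Some term of the sum there is at most $2C/\sqrt N\le\eps$. The only integers between $i_{s-1}$ and $i_{s+1}$ which $(I,n,\mm)$ mentions are $m_{s-1}$ and $m_s$. So the two configurations in that term are similar, in some order, to $(I,n,\mm)$ and $(I,n,\mm')$.

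\smallskip
(iii) \emph{If $j\ge1$, $I=I_j\setminus\{i_0\}$, and $\mm$ is an arrangement of $m_0,\dots,m_{j-1}$, then $|\tau_\mm(F_{I,n})|\le2\eps$.}

This is Lemma~\ref{low}, since $m_0<i_1$.

\smallskip
For $G\in W_j$, form the alternating sum
\[
\Lambda(G;u_0,\dots,u_j)=\sum_\rho\sgn(\rho)\,\tau_{(u_{\rho(0)},\dots,u_{\rho(j)})}(G)
\]
over all permutations $\rho$ of $\{0,\dots,j\}$. Composing $\tau_\mm$ with $d_t$ inserts the entry $\infty$ in position $t$. Moving that entry to the last position takes $j-t$ transpositions. Hence
\begin{equation}\label{boundary}
\Lambda(G;u_0,\dots,u_{j-1},\infty)=(-1)^j\Lambda(dG;u_0,\dots,u_{j-1}).
\end{equation}

Put $z_j=\Lambda(F_{I_j,n};m_0,\dots,m_j)$, and $z_{-1}=\tau(F_{\emptyset,n})=1$. By (i), equation \eqref{boundary} and Lemma~\ref{tensors}(b), the number $z_j$ is within $5(j+1)!\,\eps$ of
\[
\sum_{s=0}^j(-1)^{j+s}\Lambda\bigl(F_{I_j\setminus\{i_s\},n};m_0,\dots,m_{j-1}\bigr).
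\]
The term with $s=j$ is $z_{j-1}$. Each of the other $j$ terms has modulus at most $2\,j!\,\eps$. For $s=0$ this follows from (iii). For $0<s<j$ it follows from (ii), on pairing arrangements which differ by the exchange of $m_{s-1}$ and $m_s$.

Thus $|z_j-z_{j-1}|\le7(j+1)!\,\eps$ for $0\le j\le k$, and so
\[
|z_k-1|\le7(k+2)!\,\eps=\tfrac78 .
\]
But $z_k=0$ by Lemma~\ref{tensors}(a). This contradiction proves the theorem.
\end{proof}

\section{Algebras of functions and operators}\label{cstar}

\subsection{Definitions and notation.}

For a Banach algebra $A$, let $A_+$ be $A$ with an identity adjoined. Left Banach $A$-modules are the same as unital $A_+$-modules. The \emph{global dimension} $\dg A$ is the supremum of their projective dimensions. The \emph{bidimension} $\db A$ is the projective dimension of $A_+$ as a bimodule. It is also the supremum of the $n$ for which the continuous Hochschild cohomology $\mathcal H^n(A,Y)$ is nonzero for some Banach bimodule $Y$.

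One always has $\dg A\le\db A$. Neither number changes under an equivalent norm. If $A$ has an identity, both can be computed from unital modules, with $A$ in place of $A_+$. See \cite{Hbook} for these facts.

For a locally compact Hausdorff space $K$, put $K^{(0)}=K$, and let $K^{(r+1)}$ be the set of nonisolated points of $K^{(r)}$. We say that $K$ has \emph{infinite height} if $K^{(r)}\ne\emptyset$ for every finite $r$, and \emph{finite height} otherwise. A space with a nonempty perfect subset has infinite height, and so does the countable ordinal space $[0,\omega^\omega]$.

We quote three standard results on $C^*$-algebras.

\begin{proposition}\label{quote}
\mbox{}
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item {\rm(Johnson \cite{Jmem})} Every $C^*$-algebra of type I, in particular every commutative one, is amenable.
\item {\rm(Glimm, Sakai; see \cite[Chapter 6]{Pedersen})} A $C^*$-algebra which is not of type I has a $C^*$-subalgebra which maps onto the CAR algebra.
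\item {\rm(Kadison; see \cite[\S2.7]{Pedersen})} In an irreducible representation of a unital $C^*$-algebra, the unitary group of the algebra acts transitively on the unit vectors.
\end{enumerate}
\end{proposition}

\subsection{Two sources of diffuse subalgebras.}

\begin{proposition}\label{irreducible}
A unital $C^*$-algebra with an infinite dimensional irreducible representation is diffuse in itself.
\end{proposition}

\begin{proof}
Fix a unit vector $\Omega$ in that representation. When $N_n$ is named, choose $N_n$ orthonormal vectors. By Proposition~\ref{quote}(c), there are unitaries carrying $\Omega$ to each of them. Answer with these.
\end{proof}

\begin{proposition}\label{height}
Let $R$ be a unital $C^*$-algebra, and let $D=C(K)$ be a commutative $C^*$-subalgebra containing the identity. If $K$ has infinite height, then $D$ is diffuse in $R$.
\end{proposition}

\begin{proof}
Fix $r$. After round $n$, the second player will have a finite set $T_n\subseteq K^{(r-n)}$ and pairwise disjoint open neighborhoods $O_{n,x}$ of the points $x\in T_n$. Begin with $T_0=\{x\}$ for some $x\in K^{(r)}$, and with $O_{0,x}=K$.

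Suppose $N_n$ is named. For each $x\in T_{n-1}$, the set $O_{n-1,x}$ contains infinitely many points of $K^{(r-n)}$. Choose $N_n$ of them and give them the labels $1,\dots,N_n$. Let $T_n$ consist of all the points chosen. Give them open neighborhoods $O_{n,y}$ with pairwise disjoint closures, each inside the set $O_{n-1,x}$ from which $y$ was chosen. Take a continuous $g_n:K\to\mathbb R$ which equals the label of $y$ on each $O_{n,y}$, and answer with
\[
V_n=\{\exp(2\pi i\,s\,g_n/N_n):1\le s\le N_n\}.
\]

At the end, let $\mu$ be the uniform probability measure on $T_r$. For each $n$, the sets $O_{n,y}$ cover $T_r$ and have equal measure. So $g_n$ is uniformly distributed on $\{1,\dots,N_n\}$, and $V_n$ is orthonormal in $L^2(\mu)$. Extend $\mu$ to a state of $R$. Its GNS representation, with the cyclic vector as $\Omega$, witnesses the win.
\end{proof}

\subsection{The answer to Helemskii's questions.}

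\begin{theorem}\label{operator}
Let $A$ be a $C^*$-algebra which satisfies at least one of the following conditions.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $A$ has a commutative $C^*$-subalgebra whose spectrum has infinite height.
\item $A$ has an infinite dimensional irreducible representation.
\end{enumerate}
Then $\dg A=\db A=\infty$. More precisely, let $R=A$ if $A$ has an identity and $R=A_+$ otherwise. Then the single module $c_0(R)$ has infinite projective dimension.
\end{theorem}

\begin{proof}
Give $R$ its $C^*$-norm. In case (a), let $D$ be generated by the given subalgebra and the identity of $R$. The spectrum of $D$ contains the given spectrum as an open subset, so it has infinite height. Then $D$ is amenable by Proposition~\ref{quote}(a) and diffuse by Proposition~\ref{height}, and Theorem~\ref{main} applies.

In case (b), suppose first that $A$ is of type I. Then so is $R$, and Theorem~\ref{main} applies with $D=R$, by Propositions~\ref{quote}(a) and~\ref{irreducible}. If $A$ is not of type I, some $C^*$-subalgebra of $A$ maps onto the CAR algebra. The CAR algebra contains the continuous functions on the Cantor set, and hence a self-adjoint element whose spectrum is a Cantor set in $[1,2]$. Lift this element to a self-adjoint $h\in A$. The spectrum of $h$ contains that Cantor set, so the subalgebra generated by $h$ puts us in case (a).
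\end{proof}

\begin{corollary}
The global dimension and the bidimension are infinite for $C[0,1]$, for the compact operators and the bounded operators on an infinite dimensional Hilbert space, for every infinite dimensional simple $C^*$-algebra, and for every infinite dimensional von Neumann algebra.
\end{corollary}

\begin{proof}
Condition (a) holds for $C[0,1]$. It also holds for an infinite dimensional von Neumann algebra, which contains $\ell^\infty$ and hence a self-adjoint element with spectrum $[0,1]$. An irreducible representation of a simple algebra is faithful, so condition (b) covers the remaining cases.
\end{proof}

The lower bound $2$ now extends to all infinite dimensional $C^*$-algebras.

\begin{corollary}
Every infinite dimensional $C^*$-algebra has global dimension at least $2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{operator}, we may assume that all irreducible representations are finite dimensional. The algebra is then CCR, and the assertion for infinite dimensional CCR algebras is Lykova's theorem \cite{Lykova}.
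\end{proof}

\begin{theorem}[The dimension of $C(K)$]\label{last}
For a nonempty compact metrizable space $K$,
\[
\dg C(K)=\db C(K)=
\begin{cases}
0&\text{if $K$ is finite},\\
2&\text{if $K$ is infinite and has finite height},\\
\infty&\text{if $K$ has infinite height}.
\end{cases}
\]
In the last case, the separable module $C_0(K\times\mathbb N)$ has infinite projective dimension.
\end{theorem}

\begin{proof}
The last case is Theorem~\ref{operator}, and the first is clear. In the middle case, $\dg C(K)\ge2$ by Helemskii's theorem \cite{H72}. The upper bound is not new, but we include the short argument.

Let $J_i$ be the ideal of functions vanishing on $K^{(i)}$. Then $J_0=0$, and $J_h=C(K)$ for some $h$. The set $L_i=K^{(i)}\setminus K^{(i+1)}$ is discrete. Since $K$ is metrizable, Borsuk's theorem gives a bounded linear extension operator $C(K^{(i)})\to C(K)$. So the sequence of bimodules
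\begin{equation}\label{layers}
0\longrightarrow J_i\longrightarrow J_{i+1}\longrightarrow c_0(L_i)\longrightarrow0
\end{equation}
is admissible.

Every closed ideal of $C(K)$ is projective when $K$ is metrizable \cite[Chapter IV]{Hbook}. Thus \eqref{layers} is a projective resolution of $c_0(L_i)$ of length one, both as a left and as a right module. The tensor product of these two resolutions shows that the bimodule $c_0(L_i)\ptp c_0(L_i)$ has projective dimension at most $2$.

The map $\sum c_x\delta_x\mapsto\sum c_x\delta_x\otimes\delta_x$ is contractive. Indeed, for a finite sum its value is the average of $(\sum\omega_xc_x\delta_x)\otimes(\sum\omega_x\delta_x)$ over all choices of signs $\omega_x$. It is a bimodule map and a right inverse to multiplication. So the bimodule $c_0(L_i)$ also has projective dimension at most $2$. Induction on $i$ in \eqref{layers} now gives $\db C(K)\le2$.
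\end{proof}

For a countable Boolean algebra, then, the Banach global dimension can be read from the lattice of idempotents. It is finite exactly when finitely many successive quotients by the ideal generated by the atoms reduce the lattice to zero. In the regular ring, a countable chain of idempotents can be telescoped into a resolution of length one. After completion the maps must be bounded, and long finite chains play the role which the cardinals $\aleph_n$ play in the algebraic theory. We have not determined the exact dimension of the remaining $C^*$-algebras, those which satisfy neither condition of Theorem~\ref{operator} and are not covered by Theorem~\ref{last}.

\end{document}
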